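\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\tilde{\mathcal{O}}}
\newcommand{\pred}{\mathrm{pred}}
\newcommand{\dist}{\mathrm{dist}}

\title{Shortest Simple Paths in Undirected Graphs\\ in Polylogarithmic Time per Path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of finding the $k$ shortest simple paths between two vertices of an undirected graph with $n$ vertices and $m$ edges. The algorithm of Katoh, Ibaraki and Mine [Networks 1982] takes $\cO(k(m+n\log n))$ time, which is the cost of one shortest path computation per path. For integer lengths in $[0,W]$, we present a deterministic algorithm that takes $\tO((m+k)\log W)$ time.\footnote{We write $\tO(\cdot)$ to suppress factors polylogarithmic in $m+k$, and we assume $W\ge 2$.} It returns the exact length of each path, together with a representation from which the path can be listed in time linear in its number of edges. For polynomially bounded lengths this is optimal up to polylogarithmic factors. It also matches, up to such factors, the bound of Eppstein [SIAM J.\ Comput.\ 1998] for walks, which may repeat vertices. For arbitrary non-negative real lengths, we find all $N$ simple paths of length at most a given bound in $\tO(m+N)$ time.
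\end{abstract}

\section{Introduction}

Ranking the routes between two vertices by length is a classical problem in combinatorial optimization. We are given a graph with $n$ vertices and $m$ edges of non-negative length, two vertices $s$ and $t$, and an integer $k$, and we wish to find the $k$ shortest routes from $s$ to $t$. Such lists are used when the true objective is hard to model, or when alternatives must be kept in reserve. Applications include routing in communication and transportation networks; see the survey~\cite{EppSurvey}.

The problem has two main variants. If routes may repeat vertices, then Eppstein's algorithm~\cite{Epp} solves it in $\cO(m+n\log n+k)$ time. His algorithm reports the lengths of the routes and represents the routes themselves implicitly, since writing them out may take much longer. Repeated vertices are usually undesirable, especially in undirected graphs, where a route can go back and forth along one cheap edge. In the \emph{$k$ shortest simple paths} problem they are forbidden, and the known algorithms are far slower.

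This paper concerns simple paths in undirected graphs. Eppstein and Kurz~\cite{EK} pointed out the gap between the two variants in this setting: a walk costs constant time, while a simple path costs an entire shortest path computation. They achieved logarithmic time per simple path in graphs of bounded treewidth. We show that polylogarithmic time per path suffices in every undirected graph with polynomially bounded integer lengths.

\subsection{Related Work}

\paragraph{Directed Graphs.}
Yen~\cite{Yen} and Lawler~\cite{Lawler} partition the remaining paths according to where they branch off a known path. This gives $\cO(kn(m+n\log n))$ time, which Gotthilf and Lewenstein~\cite{GL} improved to $\cO(k(mn+n^2\log\log n))$. Already for $k=2$ the problem is equivalent to all-pairs shortest paths under subcubic reductions~\cite{VW}. The time per path drops to $\tO(m\sqrt n)$ in unweighted graphs~\cite{RZ}, and to $\tO(n)$ in planar graphs~\cite{EPR,KMW,WN}. The $\cO(n+k\log n)$ bound for bounded treewidth~\cite{EK} holds for directed graphs as well.

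\paragraph{Undirected Graphs.}
The algorithm of Katoh, Ibaraki and Mine~\cite{KIM} runs in $\cO(k(m+n\log n))$ time. To our knowledge, no published exact algorithm for general undirected graphs improves on it, other than by using a faster shortest path subroutine. Rizzi, Sacomoto and Sagot~\cite{RSS} list the paths of length at most a given bound at the same cost per path. Carlyle and Wood~\cite{CW} solve the ranking problem by binary search on such a bound. Without a bound on the length, all $s$-to-$t$ paths can be listed in time linear in the size of the input and the explicit output~\cite{Birmele}.

\subsection{Our Results and Techniques}

We obtain the following results for undirected graphs. All algorithms are deterministic. Each path or cycle is returned with its length, in a form that allows listing its edges in time linear in their number.

\begin{enumerate}
\item For non-negative real lengths and a bound $D$, let $N$ be the number of simple $s$-to-$t$ paths of length at most $D$. We find $\min\{k,N\}$ of them in $\tO(m+\min\{k,N\})$ time. See Theorem~\ref{thm:threshold}.
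\item For integer lengths in $[0,W]$, we find the $k$ shortest simple $s$-to-$t$ paths in $\tO((m+k)\log W)$ time. See Theorem~\ref{thm:main}.
\item Within the same time we find the $k$ shortest simple cycles through a given vertex. See Corollary~\ref{cor:cycles}.
\end{enumerate}

Call a simple $s$-to-$t$ path \emph{short} if its length is at most $D$. We start from the algorithm of Suurballe and Tarjan~\cite{ST} for shortest pairs of disjoint paths, adapted to find a shortest $s$-to-$t$ path through every non-tree edge of a shortest path forest. The short ones among these paths form a basis of the space spanned by all short paths. (Eppstein, McCarthy and Parrish~\cite{EMP} use closely related bases for cycles through a given edge.) Hence a subproblem can be reduced to a graph whose size is linear in the dimension of this space. The paths in the basis also have a special structure, which we call \emph{guided}. See Section~\ref{sec:witness}.

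As in Yen's scheme, we pick a path $Q$ and partition the other paths by where they leave $Q$. Instead of a shortest path, we pick a guided path that splits the basis in a balanced way. We walk along $Q$ from both ends and delete its vertices, while maintaining a shortest path forest by pivots, as in parametric shortest path algorithms~\cite{KO,CCE}. The main difficulty is that a single deletion can change the distances of almost all vertices. We show that an edge moved by a pivot must either appear in a subproblem before a certain deadline, or lie on no remaining short path. This lets us charge the pivots to the sizes of the subproblems. See Section~\ref{sec:branch}.

In Section~\ref{sec:ds} we represent the forest so that each subproblem is extracted in time nearly linear in its own size. In Section~\ref{sec:main} we charge the work at each node of the recursion to the paths outside its largest subproblem. Paying for a recursive call with a lower bound on its number of solutions is a known idea in enumeration~\cite{Birmele,Uno}.

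\section{Preliminaries}\label{sec:prel}

All graphs are undirected and have non-negative edge lengths $w(\cdot)$. Parallel edges are allowed, and loops are discarded. From now on, all paths are simple. We assume that the input graph $G$ is connected, and that lengths can be added, subtracted and compared in constant time. We write $|H|$ for the number of vertices and edges of a graph $H$.

\paragraph{Instances.}
An \emph{instance} $I=(H,a,b,D)$ consists of a connected graph $H$, two distinct vertices $a,b$, and a bound $D$. A \emph{short path} is an $a$-to-$b$ path of length at most $D$. An edge is \emph{useful} if it lies on a short path. The \emph{rank} $\rho(I)$ is the dimension of the span of the short paths, viewed as vectors in $\mathbb{F}_2^{E(H)}$.

\begin{definition}
A \emph{frame} is a spanning forest $F$ of $H$, consisting of two trees rooted at $a$ and $b$, together with a function $\phi:V(H)\to\mathbb{R}$, such that
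\begin{enumerate}[(i)]
\item $\phi(v)=\phi(u)+w(uv)$ if $uv$ is the parent edge of $v$, and
\item $\phi(x)\le\phi(y)+w(xy)$ for every edge $xy$ such that $x$ is not a root.
\end{enumerate}
\end{definition}

Running Dijkstra's algorithm from $\{a,b\}$ gives a frame. We denote by $F_v$ the subtree of $v$, and by $x\wedge y$ the lowest common ancestor of $x$ and $y$. The \emph{root path} of $v$ is the tree path from $v$ to its root. A vertex $v$ \emph{separates} $x$ and $y$ if exactly one of them is in $F_v$; in this case an edge $xy$ \emph{leaves} $F_v$. A \emph{cross edge} joins the two trees. For a non-tree edge $e=xy$, let $\kappa(e)=\phi(x)+w(e)+\phi(y)$. Conditions (i) and (ii) imply
\begin{equation}\label{eq:kappa}
\kappa(e)\ge 2\phi(v)\qquad\text{if $v$ is not a root and $e$ has an end in $F_v$.}
\end{equation}
By (ii), a $u$-to-$v$ path that contains no root, except possibly $u$, has length at least $\phi(v)-\phi(u)$.

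\paragraph{Representing paths.}
A path of $G$ is represented by a constant-size \emph{handle}, which stores its length and its first and last edges. A handle is an edge of $G$, or a concatenation of two handles, or a vertical path with at least two edges in a stored rooted forest whose edges carry handles. Each constituent may be reversed. Since a composite handle has at least two constituents, a handle can be expanded in time linear in its number of edges. Every edge of every graph that we construct carries a handle.

\paragraph{Range trees.}
We use dynamic two-dimensional range trees~\cite{WL}, with the following interface. Each point has a key and two coordinates from ordered sets. The points are stored at the leaves of binary \emph{secondary trees}, and each secondary node stores the smallest key below it. Each point lies below polylogarithmically many secondary nodes. A query with a rectangle returns polylogarithmically many secondary nodes whose leaves are exactly the points in the rectangle. Queries, insertions and deletions take amortized polylogarithmic time, and access the coordinates only through comparisons.

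\section{A Shortest Path Through Every Edge}\label{sec:witness}

In this section we fix an instance and a frame. We adapt the labeling algorithm of Suurballe and Tarjan~\cite{ST}. We give full proofs, since we need the structure of the resulting paths.

\paragraph{Labeling.}
The process \emph{cuts} vertices one by one, assigning a value $\theta(v)$ to each. It begins by cutting both roots, in a single event, with value $\theta_0=-\phi(a)-\phi(b)$. A non-tree edge $e$ is \emph{released} by the first cut vertex $v$ such that $e$ leaves $F_v$, and it receives the label $c(e)=\kappa(e)+\theta(v)$. It then \emph{offers} the value $c(e)-2\phi(u)$ to every uncut vertex $u$ such that $e$ leaves $F_u$. The next vertex $v$ to be cut is the uncut vertex with the smallest offer, with ties broken in favor of deeper vertices. We let $\theta(v)$ be this offer, and $\pred(v)$ be the edge that made it. Values and labels that are never assigned are $\infty$.

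By~\eqref{eq:kappa}, vertices are cut in non-decreasing order of $\theta$. Let $\tau(x,y)$ be the minimum of $\theta(v)$ over all $v$ that separate $x$ and $y$. Then $\tau(x,z)\ge\min\{\tau(x,y),\tau(y,z)\}$, and every non-tree edge $e=xy$ satisfies
\begin{align}
c(e)&=\kappa(e)+\tau(x,y),\label{eq:c}\\
\theta(v)&\le c(e)-2\phi(v)\qquad\text{if $v$ is not a root and $e$ leaves $F_v$.}\label{eq:theta}
\end{align}
To see~\eqref{eq:theta} for a released edge $e$, note that either $e$ made an offer to $v$, or $v$ released $e$ and~\eqref{eq:kappa} applies.

The process takes $\tO(|H|)$ time. We find the edges released by $v$ with a range tree on the preorder numbers of the ends of the unreleased edges. An edge makes its offers to two vertical paths, which form $\cO(\log|H|)$ intervals in a heavy path order~\cite{SleatorTarjan}. We keep a segment tree over this order. Each node stores the smallest label offered to the node as a whole, and the uncut vertex below it with the largest $\phi$, with ties broken by depth. A heap over the nodes gives the next vertex to cut.

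\begin{lemma}\label{lem:lower}
Every $a$-to-$b$ path that contains a non-tree edge $e$ has length at least $c(e)$.
\end{lemma}
\begin{proof}
We prove that two vertex-disjoint paths that start at the two roots and end at $u$ and $u'$ have total length at least $\phi(u)+\phi(u')+\tau(u,u')$. The lemma follows by removing $e$ from the given path and using~\eqref{eq:c}.

We use induction on the total number of edges. Write $\tau=\tau(u,u')$. By symmetry, assume that $u'\notin F_u$, so that $\theta(u)\ge\tau$. The total length is always at least $\phi(u)+\phi(u')+\theta_0$, which settles the case that $u$ is a root. Otherwise, let $f=xy$ be the first edge on the path to $u$ that enters $F_u$, with $y\in F_u$. We apply the induction hypothesis after truncating this path at $x$.

If $f$ is the parent edge of $u$, then $\tau(x,u')\ge\min\{\theta(u),\tau\}=\tau$ and $\phi(x)+w(f)=\phi(u)$, so we are done. Otherwise $f$ is a non-tree edge. Every vertex that separates $x$ and $u$ also separates $x$ and $y$. Hence $\tau(x,u')\ge\min\{\tau(x,y),\tau\}$. The subpath between $y$ and $u$ has length at least $\phi(y)-\phi(u)$. The total length is therefore at least
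\[
\phi(u)+\phi(u')+\min\{\tau(x,y),\tau\}+\kappa(f)-2\phi(u).
\]
By~\eqref{eq:kappa}, \eqref{eq:c} and~\eqref{eq:theta}, this is at least $\phi(u)+\phi(u')+\min\{\theta(u),\tau\}=\phi(u)+\phi(u')+\tau$.
\end{proof}

\paragraph{Guided paths.}
We next describe a way of growing a path from both of its ends. A \emph{position} is a pair of disjoint subtrees of $F$, whose roots are the current ends of the two growing paths. The initial position consists of the two trees of $F$. A \emph{leg} chooses one tree $X$ of the position, and an edge $xy$ of $H$ with $x$ in $X$ and $y$ in the other tree $Y$. It walks from the root of $X$ down to $x$, crosses to $y$, and discards $X$. If $y$ is the root of $Y$, then the two paths have met. Otherwise, the new position is obtained by removing the parent edge of $y$ from $Y$. Note that the next leg may cross the removed edge, from $y$ to its parent. Thus an end can \emph{climb} along the tree, using one leg per edge.

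\begin{definition}
An $a$-to-$b$ path is \emph{guided} if it is produced by a sequence of legs.
\end{definition}

A sequence of legs never revisits a vertex, since the vertices that it leaves behind are discarded. A guided path contains exactly one cross edge, namely the one crossed by its first leg.

\begin{lemma}\label{lem:upper}
For every released edge $e$ there is a guided path $P_e$ of length $c(e)$ that contains $e$. Every other non-tree edge of $P_e$ was released before $e$.
\end{lemma}
\begin{proof}
Think of cutting $v$ as removing its parent edge. This splits a component of the forest into two \emph{parts}. The parts of the initial event are the two trees. An edge released by an event joins its two parts. For each event, with value $\theta$, we construct a sequence of legs whose non-tree edges were released before the event, such that:
\begin{itemize}
\item each tree of the resulting position contains one of the two parts;
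\item if the event cuts a non-root $v$, then $v$ is the root of the tree containing it; and
\item the length walked is at most $\theta+\phi(r)+\phi(r')$, where $r,r'$ are the roots of the position.
\end{itemize}
For the initial event we take the empty sequence. Consider the event that cuts $v$. Let $f=\pred(v)$, and let $z$ be the end of $f$ in $F_v$. Every vertex below $v$ on the $z$-to-$v$ tree path was cut before $v$, as otherwise it would hold an offer from $f$ that is no larger than $\theta(v)$. We extend the sequence of the event that released $f$. Let $\theta'$ be the value of that event. One of its parts contains both $v$ and the parent of $v$; let $r$ be the root of the corresponding tree of the position.

If $z$ is in the same part as $v$, we make a leg across $f$ from the other tree, and then climb from $z$ to $v$. The length walked becomes at most
\[
\theta'+\phi(r)+\kappa(f)-\phi(v)=\theta(v)+\phi(r)+\phi(v).
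\]
Otherwise, $f$ was released by a vertex $v'$ on the $z$-to-$v$ tree path, and we just climb from $v'$ to $v$. The length walked becomes at most $\theta'+\phi(r)+2\phi(v')-\phi(v)$, which is no larger by~\eqref{eq:kappa}. In both cases the new roots are $r$ and $v$. The vertices discarded from the tree of $r$ lie in the subtree of a child of $v$ that is already cut. Hence the two trees contain the two parts created by cutting $v$.

To obtain $P_e$, we take the sequence of the event that released $e$, make a leg across $e$, and climb until the ends meet. The length is at most $c(e)$, and equality follows from Lemma~\ref{lem:lower}.
\end{proof}

We call the paths $P_e$ with $c(e)\le D$ the \emph{witnesses} of the instance.

\begin{corollary}\label{cor:basis}
\begin{enumerate}[(a)]
\item A non-tree edge $e$ is useful if and only if $c(e)\le D$.
\item The witnesses form a basis of the span of the short paths. In particular, there are exactly $\rho(I)$ useful non-tree edges.
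\item Inequality~\eqref{eq:theta} holds for every non-root $v$ and every non-tree edge $e$ with an end in $F_v$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (a) follows from Lemmas~\ref{lem:lower} and~\ref{lem:upper}. The witnesses are independent by the last statement of Lemma~\ref{lem:upper}. In a sum of $a$-to-$b$ paths, only $a$ and $b$ can have odd degree. On the other hand, a non-empty set of edges of $F$ has two vertices of odd degree in the same tree. Thus a sum of short paths is determined by its non-tree edges, all of which are useful. This proves (b). For (c), assume that $c(e)$ is finite. The path $P_e$ visits $F_v$, so it contains two edges that leave $F_v$. One of them is a non-tree edge $f$, and $c(f)\le c(e)$ by Lemma~\ref{lem:lower}. Now apply~\eqref{eq:theta} to $f$.
\end{proof}

An \emph{end segment} of an $a$-to-$b$ path is a subpath that starts at $a$ or at $b$. The following lemma provides the path on which we will branch.

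\begin{lemma}\label{lem:balanced}
Suppose that $\rho=\rho(I)\ge1$. In $\tO(|H|)$ time we can compute handles for all witnesses, and the legs of a witness $Q$ with the following property. Any end segment shared by more than $2\rho/3$ witnesses is an end segment of $Q$.
\end{lemma}
\begin{proof}
Call an edge \emph{popular} if more than $2\rho/3$ witnesses contain it. There is at most one popular edge at each of $a$ and $b$, and at most two at any other vertex. Let $\pi$ be the maximal path of popular edges that starts at $a$. Let $\alpha(P)$ be the number of edges in the longest common prefix of $P$ and $\pi$. Define $\beta(P)$ in the same way from $b$.

We choose $Q$ such that at least $\rho/3$ witnesses $P$ have $\alpha(P)\le\alpha(Q)$, and at least $\rho/3$ have $\beta(P)\le\beta(Q)$. Each condition rules out fewer than $\rho/3$ witnesses, so $Q$ exists. Suppose that more than $2\rho/3$ witnesses share an end segment, say at $a$. This segment is a prefix of $\pi$, and one of these witnesses has $\alpha(P)\le\alpha(Q)$. Hence it is also a prefix of $Q$.

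\emph{Time complexity.}
The proof of Lemma~\ref{lem:upper} arranges all of its sequences in a tree with $\cO(|H|)$ nodes. Each node adds at most one edge and two vertical paths of $F$ to the sequence of its parent. This gives the handles. To find the popular edges, we add the number of witnesses below each node to the counters of the edges that it adds. Next, number the vertices of $\pi$ by $0,\dots,h$. Give each edge outside $\pi$ that touches $\pi$ the smallest number of one of its ends. Then $\alpha(P)$ is the minimum of $h$ and the numbers of the edges of $P$, and it can be propagated down the tree of sequences. Altogether we perform $\cO(|H|)$ additions and minimum queries on paths of $F$, each in logarithmic time~\cite{SleatorTarjan}.
\end{proof}

\section{Branching off a Guided Path}\label{sec:branch}

This section and the next one are devoted to the proof of the following lemma.

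\begin{lemma}\label{lem:branch}
Given an instance $I=(H,a,b,D)$, a frame, and the legs of a short guided path $Q$, we can partition the other short paths into non-empty groups, and construct an instance $J$ for each group, such that:
\begin{enumerate}[(a)]
\item The short paths of $J$ are in bijection with the group. The bijection replaces each edge of $J$ with a fixed path of $H$, and adds fixed end segments of $Q$.
\item The paths of the group share an end segment that is not an end segment of $Q$.
\item The group spans a space of dimension at most $\rho(J)$. The graph of $J$ has size $\cO(\rho(J))$, and it has no more edges than $H$.
\end{enumerate}
The instances are produced one by one, along with their ranks. At any moment, the time spent is $\tO(|H|+R)$, where $R$ is the total rank of the instances produced so far.
\end{lemma}

\subsection{The Procedure}

\paragraph{Strategy.}
We follow the legs of $Q$. We maintain a \emph{current instance} and a frame for it, whose roots are the current ends of the two growing paths. The short paths of the current instance correspond to the short paths of $I$ that agree with the portions of $Q$ walked so far.

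We keep the current graph \emph{clean}, meaning that every vertex outside $Q$ has degree at least three. A vertex outside $Q$ of degree one is deleted. One of degree two is suppressed, by merging its parent edge with its other edge $e$. The merged edge is a tree edge if and only if $e$ was, and we regard it as the same edge as $e$. If it is a loop, we delete it. These operations preserve the short paths and the frame conditions, and they never increase a degree. We clean the graph before the first leg.

\paragraph{A leg.}
Suppose that a leg walks down the tree path $p_1,\dots,p_\ell$ and then crosses to $p_{\ell+1}$. Throughout the leg we use the name $b$ for the root that does not move. The leg consists of steps $j=1,\dots,\ell$. In step $j$ the roots are $p_j$ and $b$, and we call the tree of $p_j$ the \emph{cell}. A step has three phases.

\begin{enumerate}
\item \emph{Raise.} While some edge $xy$ joins a vertex $x\ne p_j$ of the cell to a vertex $y$ outside the cell, choose one that minimizes $\phi(y)+w(xy)-\phi(x)$. Add this amount to $\phi$ on the entire cell, and make $xy$ the parent edge of $x$. This \emph{pivot} moves $F_x$ out of the cell. We call it a \emph{split} if $x$ is on $Q$, and a \emph{hop} otherwise. When no such edge remains, delete all vertices of the cell other than $p_j$.
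\item \emph{Branch.} Consider each edge $g$ at $p_j$ other than the edge of $Q$. Its group consists of the short paths that start with $g$. If the group is not empty, \emph{report} the non-tree edges used by its paths; these include $g$. Form an instance $J$, with the current roots and bound, from the reported edges and the tree paths from their ends other than $p_j$ to $b$. In these tree paths, suppress all vertices of degree two other than $b$ and the ends of reported edges.
\item \emph{Advance.} If $p_{j+1}=b$, stop. Otherwise, subtract $w(p_jp_{j+1})$ from the bound, delete $p_j$, and delete the \emph{expired} edges, which are defined below. Make $p_{j+1}$ a root by turning its parent edge into a non-tree edge, and clean the graph.
\end{enumerate}

The choice of the pivots maintains the frame conditions. The vertices deleted in the first phase can reach $b$ only through $p_j$, so they lie on no short path. The vertices that start the leg in the tree of $b$ never enter the cell, and they include all vertices of $Q$ that remain after the leg. Their ancestor relations, and the edges of $Q$ between them, are unchanged until $p_{\ell+1}$ becomes a root. Hence the next leg of $Q$ again walks down a tree path of the current frame and then follows a cross edge.

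\paragraph{Deadlines.}
At any moment of step $j$, the \emph{exit index} $\gamma$ is the smallest $i>j$ such that $p_i$ is outside the cell. To \emph{stamp} a non-tree edge is to set its \emph{deadline} to the current exit index. We use the following rules.
\begin{itemize}
\item At the start of a leg, we stamp every non-tree edge outside $Q$ that has an end in the cell.
\item At a hop at $x$, we stamp every non-tree edge that has an end in $F_x$. The edge that enters the forest then passes its stamp to the former parent edge of $x$.
\item An edge loses its stamp when it is reported, or when it enters the forest in a split.
\item At the end of step $j$, the edges that still carry the deadline $j+1$ expire.
\end{itemize}

\subsection{Analysis}

In step $j$, and for $i>j$, call a vertex \emph{$i$-free} if its root path avoids $p_j,\dots,p_{i-1}$. Such a vertex is outside the cell, so pivots do not change its root path. Making one of $p_{j+1},\dots,p_{i-1}$ a root does not change it either, and cleaning only removes vertices from it. Thus \emph{an $i$-free vertex remains $i$-free until step $i$}.

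Every vertex outside the cell is $\gamma$-free. This applies to $p_\gamma$, so the exit index does not exceed $\gamma$ before step $\gamma$. Consequently, stamping an edge that already has a stamp never postpones its deadline. Moreover, $p_i$ is $i$-free after a split at $p_i$, so a leg has at most $\ell$ splits.

\begin{lemma}\label{lem:structure}
In step $j$, for every $j<i\le\ell+1$, either $p_i$ is $i$-free or its parent edge is the edge $p_{i-1}p_i$ of $Q$. Hence the vertices of $Q$ in the cell form the tree path $p_j,\dots,p_{\gamma-1}$, and a hop moves no vertex of $Q$.
\end{lemma}
\begin{proof}
The first statement holds at the start of the leg. If the parent edge of $p_i$ is $p_{i-1}p_i$, then before step $i$ it can change only in a split at $p_i$, after which $p_i$ is $i$-free. The second statement follows, since a vertex of the cell is not $i$-free for any $i$.
\end{proof}

In particular, edges of $Q$ are never stamped. The next lemma is the key to the procedure.

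\begin{lemma}\label{lem:expire}
An expired edge is not useful in the current instance.
\end{lemma}
\begin{proof}
Assume inductively that the earlier expirations destroyed no short path. Let $e$ expire with deadline $\gamma$, and consider the last moment at which it received a stamp. At that moment $e$ was a non-tree edge outside $Q$ with an end in the cell, and the exit index was $\gamma$. This is also true of a stamp passed on at a hop, because the former parent of $x$ remains in the cell.

Suppose that $e$ was useful at that moment. By Lemma~\ref{lem:upper} and Corollary~\ref{cor:basis}(a), applied to the frame of that moment, $e$ lay on a short path $P$ with exactly one cross edge. The edge $p_{\gamma-1}p_\gamma$ was a cross edge. If $P$ followed $Q$ up to $p_\gamma$, then it could not return to the cell, and so it would not contain $e$. Hence $P$ leaves $Q$ at some $p_i$ with $i<\gamma$, and belongs to a group of step $i$. The edge $e$ is still a non-tree edge in that step, so it is reported and loses its stamp, a contradiction. Thus $e$ was not useful when it was stamped, and it cannot become useful later.
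\end{proof}

It follows that the groups partition the short paths of $I$ other than $Q$. Property (b) of Lemma~\ref{lem:branch} holds by construction. A path of a group consists of reported edges, and of tree paths that connect their ends to each other and to $b$. This gives (a). After the first phase, the forest is a frame for the graph in which $g$ is the only edge at $p_j$. By Corollary~\ref{cor:basis}(b), exactly $\rho(J)$ edges are reported, so $J$ has size $\cO(\rho(J))$. The edges of $J$ stand for edge-disjoint paths of $H$. Finally, the bijection in (a) extends to a linear map, since we may include the added end segments in the image of $g$. This proves (c).

We now bound the amount of change in the forest. The \emph{volume} of a set of vertices is the sum of their degrees. Let $\Lambda$ be the total volume of the cells at the starts of all legs, plus the total volume of the subtrees moved by all hops.

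\begin{lemma}\label{lem:volume}
At any moment, $\Lambda=\cO(|H|+R)$.
\end{lemma}
\begin{proof}
We regard a stamp as a single object from the time it is placed on an unstamped edge until it disappears, even if it is renewed or passed on. A stamp disappears through a report, an edge deletion or a split, and at most $|H|$ stamps exist at once. There are $R$ reports, and at most $|H|$ edge deletions and $|H|$ splits. Hence there are $\cO(|H|+R)$ stamps in total. No stamp survives its leg.

\emph{Starts of legs.}
Suppose that the cell has $\nu$ vertices and contains $\sigma$ ends of non-tree edges. Its volume is $2(\nu-1)+\sigma$, which is at least $3(\nu-\ell)$ because the graph is clean. Therefore $\nu\le\sigma+3\ell$, and the volume is at most $3\sigma+6\ell$. All but one of the $\sigma$ ends belong to edges that receive new stamps, and the values $\ell$ sum to at most $|H|$.

\emph{Hops.}
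Suppose that $F_x$ has $\nu$ vertices and contains $\sigma$ ends of non-tree edges, just before the hop. Its volume is $2\nu-1+\sigma$, which is at least $3\nu$ by Lemma~\ref{lem:structure}. Therefore $\nu\le\sigma-1$, and the volume is at most $3(\sigma-1)$. We charge it to the $\sigma-1$ ends that do not belong to the entering edge $xy$. It remains to show that each stamp is charged at most twice.

Give each new stamp two \emph{tokens}, one at each end of its edge. Charging an end marks the token there as spent. When $xy$ passes its stamp to the former parent edge $ux$, the token at $x$ moves to $u$, and the token at $y$ moves to $x$. When a vertex is suppressed, a token at that vertex moves to its parent. We claim that a spent token always sits at a $d$-free vertex, where $d$ is the deadline of its stamp. It is then outside the cell, and cannot be charged again.

Right after a hop, all vertices of $F_x$ are $\gamma$-free and all stamps involved have deadline $\gamma$. This covers the tokens that were just spent, as well as the token that moves from $y$ to $x$. The token that moves from $x$ to $u$ was in the cell and was not charged, so it is unspent. The claim is preserved afterwards, since deadlines are never postponed and the parent of a $d$-free vertex is $d$-free.
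\end{proof}

\section{Efficient Implementation}\label{sec:ds}

Two tasks remain. We must perform the splits, which may move large subtrees and are not covered by Lemma~\ref{lem:volume}. We must also find the edges to report without inspecting the entire graph.

\subsection{Representing the Frame}

\paragraph{Classes.}
Let $M_j=\{2^h\lceil j/2^h\rceil : h\ge0\}$. The elements of $M_j$ partition the integers from $j$ onwards into \emph{blocks}, each starting at an element of $M_j$. When $j$ is incremented, only the first block $[j,j+2^r)$ changes. It loses $j$, and the rest of it is divided into blocks of lengths $1,2,\dots,2^{r-1}$. Hence each index $i\le\ell$ belongs to $\cO(\log|H|)$ different blocks during a leg.

In step $j$, the \emph{anchors} are $b$ and the vertices $p_i$ with $i\in M_j$ and $i\le\ell$. Each vertex belongs to the \emph{class} of the first anchor on its root path. There are $\cO(\log|H|)$ classes, and each of them is connected in the forest.

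\paragraph{Records.}
Each class has its own rooted tree of \emph{records}, which changes only by the insertion of leaves. Each vertex has one current record, in the tree of its class, and we identify the two when convenient. Obsolete records stay in place. To \emph{renew} a vertex is to give it a new record. For an anchor, this is the root of a new record tree. For any other vertex, it is a new leaf below the record of its parent, attached by a copy of its parent edge. We renew the following vertices, from top to bottom:
\begin{enumerate}
\item at the start of a leg, the vertices of the cell (at the first leg, all vertices);
\item at a hop at $x$, the vertices of $F_x$;
\item at a split at a vertex $p_i$ that is not an anchor, the vertices of $F_{p_i}$ that were in the class of $p_i$;
\item when new anchors appear within a leg, the vertices of their classes.
\end{enumerate}

The record tree of a class thus contains a subdivision of the class; the subdividing records come from suppressed vertices. The record of each anchor $p_i$ is the root of its record tree. The record of $b$ may have obsolete ancestors, which is harmless. Let $\delta(v)$ be the distance of the record $v$ from the root of its record tree. Then $\phi-\delta$ is constant on each class, and we represent $\phi$ by one offset per class. Jump pointers give lowest common ancestors and preorder comparisons in logarithmic time. Inserting a leaf does not change the relative order of the existing records.

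\begin{lemma}\label{lem:renew}
The total volume of all renewals is $\cO(|H|+\Lambda\log|H|)$.
\end{lemma}
\begin{proof}
The first two kinds of renewals have volume $\cO(|H|+\Lambda)$. The other two kinds affect only vertices that started the leg in the cell. It suffices to show that they affect a vertex $v$ only $\cO(\log|H|)$ times during a part of a leg in which no hop moves $v$. During such a period, the first vertex $p_h$ of the leg on the root path of $v$ does not change. (If there is none, then $v$ is not renewed.)

Suppose that $v$ is renewed because of a split at $p_i$. Then $p_h,\dots,p_i$ is a tree path without anchors, so $h$ and $i$ are in the same block. Afterwards $v$ is $i$-free, so it stays outside the cell until step $i$. By then the block has been divided, because $i$ is not its first element.

Suppose next that $v$ is renewed because $p_i$ becomes an anchor. Then $i$ is in the block that is being divided, which is the first one. If $h$ were in a later block, then by Lemma~\ref{lem:structure} the root path of $p_h$ would reach $p_i$ along $Q$, and would meet another anchor first. Hence $h$ is also in the block being divided. In total, $v$ is renewed at most twice for each block that contains $h$.
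\end{proof}

\paragraph{Pivots.}
Each non-tree edge $xy$ gives two \emph{arcs}, $(x,y)$ and $(y,x)$. When a vertex is renewed, we delete and reinsert the arcs of its edges. For each ordered pair of classes, we keep a heap of the arcs $(x,y)$ between them, with keys $\delta(y)+w(xy)-\delta(x)$. Arcs that start at $p_j$ are discarded from these heaps when encountered. The cell is a union of classes, which we identify by following the parent edges of the anchors. We find the next pivot by inspecting $\cO(\log^2|H|)$ heaps, and we raise the cell by changing $\cO(\log|H|)$ offsets. The stamped edges are kept in lists by deadline.

\subsection{Finding the Edges of a Group}

Consider the second phase of step $j$. All vertices other than $p_j$ are now in the tree of $b$. We ignore the class $\{p_j\}$ and the arcs incident to it. An arc $(x,y)$ is a \emph{detour} from a vertex $z$ if $y\notin F_{z\wedge x}$. Its \emph{cost} is
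\[
\kappa(xy)-2\phi(z\wedge x)=\dist(z,x)+w(xy)+\phi(y)-\phi(z),
\]
where $\dist$ denotes distance in the tree. The cost is non-negative by~\eqref{eq:kappa}.

\begin{lemma}\label{lem:detour}
With amortized polylogarithmic time per new record and per arc insertion or deletion, we can store each arc in polylogarithmically many range trees and support the following query in polylogarithmic time. Given $z$, return a set of secondary nodes, each with a shift, such that:
\begin{enumerate}[(i)]
\item each arc below a returned node is a detour from $z$ whose cost is at most its key plus the shift;
\item each detour from $z$ appears below some returned node for which equality holds.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Data structure.}
We maintain a centroid decomposition of each record tree by partial rebuilding~\cite{Overmars}. The weight of a record is one plus the number of arcs ever inserted that start at it. A new leaf joins the components that contain its parent, and also forms a singleton component. We rebuild the decomposition of a component when its weight has grown by a quarter since it was built. A child component then has at most $3/4$ of the weight of its parent component, so the depth is logarithmic.

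For each centroid $q$ and each record tree $Y$, consider the arcs $(x,y)$ with $x$ in the component of $q$ and $y$ in $Y$. If $Y$ contains $q$, we omit the arcs for which $y$ is a descendant of $x\wedge q$. We store the remaining arcs, if there are any, in a range tree. The coordinates of $(x,y)$ are the preorder position of $y$ and the depth of $x\wedge q$. Its key is $\dist(q,x)+w(xy)+\delta(y)$. These data do not depend on the offsets or on the parent edges of the anchors. Rebuilding a component takes time nearly linear in its weight, which gives the update time.

\emph{Query.}
Imagine attaching the record tree of each anchor other than $b$ to the record of the parent of that anchor. This gives a tree $T$ that contains a subdivision of the tree of $b$. Since there are logarithmically many classes, we can evaluate distances, lowest common ancestors and preorder comparisons in $T$ in polylogarithmic time.

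For the record tree $X$ of each class, let $z_X$ be its record closest to $z$ in $T$. For each centroid $q$ whose component contains $z_X$, and the record tree $Y$ of each class, we select the stored arcs $(x,y)$ such that
\begin{equation}\label{eq:select}
y\text{ is a descendant in $T$ of neither }z\wedge q\text{ nor }x\wedge q.
\end{equation}
The first condition excludes an interval of the preorder of $Y$. The second one holds automatically, unless $Y\ne X$ and $Y$ hangs in $T$ below a record $u$ of $X$. In that case it says that $x\wedge q$ is deeper than $u\wedge q$, where $u$ is the lowest such record. Thus two rectangle queries suffice. We choose the shift so that the key plus the shift is
\[
\dist(z,q)+\dist(q,x)+w(xy)+\phi(y)-\phi(z).
\]

\emph{Correctness.}
One of $z\wedge q$ and $x\wedge q$ is an ancestor of $z\wedge x$, so each selected arc is a detour. The triangle inequality then gives (i). Given a detour $(x,y)$ with $x$ in $X$, some centroid $q$ on the $z_X$-to-$x$ path has both $z_X$ and $x$ in its component. This $q$ lies on the $z$-to-$x$ path. Hence $z\wedge q$ and $x\wedge q$ are descendants of $z\wedge x$, condition~\eqref{eq:select} holds, and we have equality. This gives (ii).
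\end{proof}

\paragraph{The search.}
Let $g=p_jz_0$ be an edge considered in the second phase. Let $c$ and $\theta$ refer to the labeling process in the graph in which $g$ is the only edge at $p_j$. We have $c(g)=w(g)+\phi(z_0)-\phi(b)$. If this exceeds the current bound $D$, then the group is empty. Otherwise we run Dijkstra's algorithm in the following implicit directed graph, starting at $g$ with label $c(g)$, until the labels exceed $D$.
\begin{itemize}
\item A non-tree edge leads to its ends other than $p_j$, at cost zero.
\item A vertex $z$ leads to each node returned by Lemma~\ref{lem:detour}, at a cost equal to the shift plus the smallest key of the node.
\item A secondary node leads to its children, at a cost equal to the increase in the smallest key.
\item A leaf leads to the edge of its arc, at cost zero.
\end{itemize}
All costs are non-negative. We report the edges whose labels are at most $D$.

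\begin{lemma}\label{lem:search}
The search reports exactly the non-tree edges used by the group of $g$. It takes $\tO(\rho(J))$ time, and so does the construction of $J$.
\end{lemma}
\begin{proof}
\emph{Correctness.}
By Lemma~\ref{lem:detour}, the search computes shortest paths in the graph in which an edge $e$ leads to every detour from an end of $e$, at the cost of that detour. By Corollary~\ref{cor:basis}(a), it suffices to show that these labels equal $c(\cdot)$.

Let $z$ be an end of $e$, let $e'=(x,y)$ be a detour from $z$, and let $v=z\wedge x$. Then $v$ is not a root and $e'$ leaves $F_v$. By~\eqref{eq:c} and Corollary~\ref{cor:basis}(c),
\[
c(e')\le\kappa(e')+\theta(v)\le c(e)+\kappa(e')-2\phi(v).
\]
Hence the labels are at least $c(\cdot)$. Conversely, $g$ is the only cross edge, so any other released edge $e'=xy$ is released by a non-root $v$, say with $x\in F_v$. Let $e=\pred(v)$, and let $z$ be its end in $F_v$. Then $z\wedge x\in F_v$, so $(x,y)$ is a detour from $z$ of cost at most $\kappa(e')-2\phi(v)=c(e')-c(e)$. By induction on the order of release, the labels are at most $c(\cdot)$.

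\emph{Time complexity.}
All out-degrees are polylogarithmic. Each settled vertex is an end of a reported edge. Each settled secondary node lies above a leaf of a reported edge, namely its leaf of smallest key. Thus the search settles $\tO(\rho(J))$ nodes. To construct $J$, we sort $b$ and the ends of the reported edges in the preorder of $T$, and add the lowest common ancestors of consecutive vertices. Each resulting tree edge of $J$ consists of logarithmically many vertical paths in record trees and parent edges of anchors, which gives its handle.
\end{proof}

By Lemmas~\ref{lem:volume} and~\ref{lem:renew}, the procedure performs $\tO(|H|+R)$ pivots, stampings, renewals, deletions and arc updates. Each takes amortized polylogarithmic time. An empty group is charged to its edge $g$, which is about to be deleted. The other groups take $\tO(R)$ time by Lemma~\ref{lem:search}, and a search in progress takes $\tO(|H|)$ time. This completes the proof of Lemma~\ref{lem:branch}.

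\section{Listing the Paths}\label{sec:main}

\paragraph{The recursion.}
We grow a tree of instances, whose root is $I_0=(G,s,t,D)$. We first compute $\rho(I_0)$, and stop if it is zero. An instance is \emph{pending} until it is \emph{processed}. To process it, we compute a frame, choose $Q$ by Lemma~\ref{lem:balanced}, and create its children by Lemma~\ref{lem:branch}. Each instance keeps handles for the two end segments that extend its short paths to $s$-to-$t$ paths of $G$. Define
\[
\mu(I)=\begin{cases}\rho(I)&\text{if $I$ is pending,}\\ 1+\sum_{J\text{ child of }I}\mu(J)&\text{if $I$ is processed.}\end{cases}
\]
The paths $Q$ of the processed instances, together with the witnesses of the pending ones, give $\mu(I_0)$ distinct short paths of $I_0$. We maintain $\mu(I_0)$ in a counter, and process pending instances, in any order, as long as $\mu(I_0)<k$. We then output these paths, or $k$ of them if there are more. There is one exception. If the children created for a single instance reach a total rank of $k$, we interrupt its processing and output $k$ of their witnesses.

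\begin{theorem}\label{thm:threshold}
Let $G$ be a connected undirected graph with $m$ edges of non-negative real length. Given vertices $s,t$, a bound $D$ and an integer $k$, let $N$ be the number of simple $s$-to-$t$ paths of length at most $D$. Handles for $\min\{k,N\}$ of these paths can be computed deterministically in $\tO(m+\min\{k,N\})$ time.
\end{theorem}
\begin{proof}
\emph{Correctness.}
By Lemma~\ref{lem:branch}, each short path is either the path $Q$ of exactly one processed instance, or belongs to exactly one pending instance. Hence we output $k$ distinct short paths, unless no pending instance remains, in which case we output all of them.

\emph{Time complexity.}
Let $K=\min\{k,N\}$. Every instance has at most $m$ edges, and hence rank at most $m$. Processing the last instance and computing the output therefore take $\tO(m+K)$ time. To bound the earlier work, consider the tree just before the last instance is processed. At this point $\mu(I_0)\le K$.

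The witnesses of a processed instance $I$ are independent. By Lemma~\ref{lem:branch}(c), at most $\rho(J)$ of them belong to the group of a child $J$. Thus $\rho(I)\le1+\sum_J\rho(J)$, and by induction $\rho(I)\le\mu(I)$ for all instances. Call one child of $I$ with the largest $\mu$ \emph{heavy}, and the other children \emph{light}. By Lemmas~\ref{lem:balanced} and~\ref{lem:branch}(b), at most $2\rho(I)/3$ witnesses belong to the group of the heavy child. Therefore
\[
\rho(I)/3\le 1+\sum_{J\text{ light}}\rho(J)\le 1+\sum_{J\text{ light}}\mu(J).
\]
If $I\ne I_0$, then its graph has size $\cO(\rho(I))$, and this also bounds the rank of its heavy child. Hence processing $I$ takes $\tO(1+\sum_{J\text{ light}}\mu(J))$ time. The root takes $\tO(m)$ additional time.

A light child $J$ of $I$ has $\mu(J)\le\mu(I)/2$. Thus each of the $\mu(I_0)$ paths counted by $\mu$ is counted in at most $\log_2K$ light instances. There are at most $K$ processed instances, so the total time is $\tO(m+K)$.
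\end{proof}

Our main result now follows by a binary search on the bound, as in~\cite{CW}.

\begin{theorem}\label{thm:main}
Let $G$ be a connected undirected graph with $m$ edges and integer lengths in $[0,W]$. The $k$ shortest simple $s$-to-$t$ paths, or all of them if there are fewer than $k$, can be computed deterministically in $\tO((m+k)\log W)$ time. The paths are returned in sorted order with their lengths, and each can be listed in time linear in its number of edges.
\end{theorem}
\begin{proof}
We apply Theorem~\ref{thm:threshold} with $D=nW$. If it returns fewer than $k$ paths, then there are no others. Otherwise, with $\cO(\log(nW))$ further applications, we find the smallest integer $D^*$ for which it returns $k$ paths. The run with bound $D^*-1$ returns all $k'<k$ paths shorter than $D^*$. The run with bound $D^*$ returns at least $k-k'$ paths of length exactly $D^*$. We take the former paths and $k-k'$ of the latter, and sort them.
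\end{proof}

\begin{corollary}\label{cor:cycles}
Under the same assumptions, the $k$ shortest simple cycles through a given vertex $v$ can be computed in $\tO((m+k)\log W)$ time.
\end{corollary}
\begin{proof}
Number the edges at $v$ in binary. For each of the $\cO(\log m)$ bit positions, split $v$ into two vertices $s$ and $t$ according to this bit. If they are connected, apply Theorem~\ref{thm:main}. The $s$-to-$t$ paths correspond to the cycles whose two edges at $v$ differ in this bit. For a bound $D$, one of two cases holds. If some list contains $k$ cycles of length at most $D$, we use them. Otherwise the lists contain all such cycles, and we remove duplicates by keeping each cycle only for the first bit in which its two edges differ. We finish with the binary search of Theorem~\ref{thm:main}.
\end{proof}

\section{Final Remarks}

We have not tried to optimize the polylogarithmic factors. Integrality of the lengths is used only in the binary search, and we leave open whether the $k$ shortest simple paths can be found in $\tO(m+k)$ time for arbitrary real lengths. It would also be interesting to obtain polylogarithmic time per path in directed planar graphs. Our arguments do not apply there, since they rely on walking along tree paths in both directions.

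\end{document}
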